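\documentclass[aps,pra,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PP}{\mathbb P}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Exact fractal dimensions of metallic wavefunctions on a random-regular graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling of all positive wavefunction moments in the metallic phase of the Anderson model on a random-regular graph. The results are rigorous, and hold for every branching number $k\ge2$ and all the way to the Anderson transition. Typical samples are ergodic: $D_q=1$ for all $q>0$, and no metallic eigenstate has an amplitude larger than $(\log N)^C/\sqrt N$. Ensemble averages behave differently. At the band center, the averaged $q$-moment is of exact order $N^{-\tau_q}$ with $\tau_q=\min(q-1,k+1/2)$. The correlated volume $N_q$ therefore stays bounded if and only if $q\le k+3/2$. Higher moments are dominated by rare pairs of sites with identical neighbors. We also show that the correlated volumes with $q>1$, defined with an energy average, diverge at the transition.
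\end{abstract}
\maketitle

\section{Introduction}

The Anderson model on a random-regular graph (RRG) is a standard testing ground for the idea that a metal can be extended without being ergodic. A non-ergodic phase was proposed in Refs.~\cite{DeLuca,KAI}. The supersymmetric theory predicts instead an inverse participation ratio of order $1/N$ in the whole metal, with a prefactor that diverges at the critical disorder $W_c$~\cite{MF,TM}. For branching number $k=2$, the numerical estimate is $W_c\approx18.17$~\cite{TMc}.

Pino and Roman~\cite{PR} addressed the question by diagonalizing graphs with up to $4\times10^6$ sites. They described the moments of the wavefunction by fractal dimensions $D_q$ and correlated volumes $N_q$. Their fits gave $D_1=D_2=1$ at weak and intermediate disorder, and they saw no divergence of the volumes up to $W\approx15$. A non-ergodic regime at $15<W<W_c$ remained compatible with their data.

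The rigorous results that we know of do not reach individual eigenstates in that regime. Bounds on the largest amplitude are known without disorder~\cite{BHY,HY}, and quantum ergodicity is known at weak disorder~\cite{AS}. A recent preprint~\cite{OA} obtains GOE statistics and a conditionally Gaussian limit law for the amplitudes, again at sufficiently weak disorder. Liu and Lopatto~\cite{LL} reach the mobility edge for Gaussian disorder and large degree. Their observable is the intensity averaged over an $N$-independent energy window, which contains of order $N$ states.

Here we find the order of every positive moment of a single eigenstate at the band center, assuming only that the infinite tree is metallic. This proves $D_1=D_2=1$ up to the transition and excludes the non-ergodic scenario. It also shows that the averaged moments do not obey $D_q=1$ for all $q$: there is a kink at $q=k+3/2$, whatever the disorder.

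The kink is caused by \emph{twins}, two sites whose neighbors, apart from each other, coincide. In clean graphs such topologically equivalent nodes are known to carry compact states~\cite{TEN}, and a related mechanism produces narrow resonances on quantum graphs~\cite{GSS}. Spectra with $D_1=1$ and a kink at some $q>1$ have been found by the cavity method in models with arbitrarily weak links~\cite{CSTV,VKLA}. The present model has no weak links, and its kink is absent in typical samples.

\section{Model and wavefunction moments}\label{sec:model}

Fix $k\ge2$ and put $d=k+1$. The Hamiltonian is
\begin{equation}
H=A+\operatorname{diag}(\phi_1,\dots,\phi_N),
\end{equation}
where $A$ is the adjacency matrix of a uniformly random simple $d$-regular graph, and the $\phi_x$ are independent and uniform in $[-W/2,W/2]$, with $W>0$. Brackets denote the average over graph and potentials. We write $G(z)=(H-z)^{-1}$ with $\eta=\im z>0$. The unit vector at site $x$ is $\delta_x$, and its spectral measure is $\sigma_x$.

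On the infinite tree, the cavity Green's function obeys~\cite{AAT}
\begin{equation}\label{eq:cavity}
\Gamma\overset{\rm law}{=}\Big(\phi-z-\sum_{i=1}^k\Gamma_i\Big)^{-1},
\end{equation}
where the $\Gamma_i$ are independent copies of $\Gamma$, independent of $\phi$. We call $(E,W)$ \emph{metallic} unless $\im\Gamma\to0$ in probability as $z$ and the disorder tend jointly to $E$ and $W$. We will see that the metal is an open set, and that in it $\Gamma$ converges in law to a variable with $\im\Gamma>0$ almost surely. So this is the usual delocalized phase of the Bethe lattice. It contains $E=0$ at weak disorder~\cite{Klein}, and its boundary defines $W_c$.

For a normalized real eigenvector put $I_q(\psi)=\sum_x|\psi(x)|^{2q}$. Unless stated otherwise, $\psi$ is the eigenvector whose eigenvalue is closest to $E$. For $E=0$ this is the observable of Ref.~\cite{PR}. The fractal dimensions and the finite-size correlated volumes are
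\begin{equation}
D_q=\lim_{N\to\infty}\frac{\log_N\av{I_q}}{1-q},\qquad
\widetilde N_q=\big(N^{q-1}\av{I_q}\big)^{1/(q-1)} .
\end{equation}
At $q=1$ the finite-$N$ expressions are defined by continuity, so that $\log(N/\widetilde N_1)$ is the mean participation entropy. The volume $\widetilde N_q$ is the power mean of order $q-1$ of $N|\psi(x)|^2$, with weights $|\psi(x)|^2$. It is therefore non-decreasing in $q$, and Jensen's inequality gives $\widetilde N_q\ge1$ for $q>0$.

Below, $N$ is large and $(E,W)$ ranges over a compact subset of the metal. Positive constants $c,C$ may depend on this set, on $k$ and on $q$. The symbol $\asymp$ means equality up to such constants.

\begin{theorem}[Averaged moments]\label{th:av}
If $|E|<W/2$, then for every $q>0$
\begin{equation}\label{eq:main}
\av{I_q}\asymp N^{-\tau_q},\qquad \tau_q=\min\big(q-1,\;k+\tfrac12\big).
\end{equation}
For $0<q\le k+3/2$, including $q=1$, we have $D_q=1$ and $1\le\widetilde N_q\le C$. For $q>k+3/2$ we have $D_q=(k+\frac12)/(q-1)<1$. The condition $|E|<W/2$ is needed only for the lower bound on $\av{I_q}$ at $q>k+3/2$.
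\end{theorem}

\begin{theorem}[Typical samples]\label{th:typ}
There is a set $\mathcal T$ of graphs, of probability $1-O(N^{1-k})$, such that $\av{I_q\,|\,\mathcal T}\asymp N^{1-q}$ for every $q>0$. Moreover, fix $W$ and a compact set of metallic energies. With probability $1-O(N^{1-k})$, all eigenvectors with eigenvalue in that set satisfy
\begin{equation}\label{eq:sup}
\max_x|\psi(x)|\le(\log N)^C/\sqrt N .
\end{equation}
\end{theorem}

We use the Ward identity $\|G\delta_x\|^2=\im G_{xx}/\eta$ and three standard tools.
\begin{itemize}
\item[(T1)] \emph{Spectral averaging}~\cite{AW}. If $P$ is an orthogonal projection with $P\delta_x=\delta_x$, the spectral measures of $H+tP$ obey $\int dt\,\sigma_x(J)\le|J|$ for every interval $J$.
\item[(T2)] \emph{Fractional moments}~\cite{AW}. The average of $|G_{xy}|^{1/2}$ over $\phi_x,\phi_y$ alone is at most $CW^{-1/2}$, uniformly in $\eta\ge0$ and in the rest of the Hamiltonian.
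\item[(T3)] \emph{Pairing model}~\cite{Wormald}. Give each site $d$ half-edges and pair all half-edges uniformly. The result is simple with probability at least $c$, and it is then the RRG. It converges locally to the tree. A function that changes by at most $C/N$ when two pairs are switched, or one potential is changed, deviates from its mean by more than $t$ with probability at most $Ce^{-cNt^2}$. A fixed simple graph with $l$ edges and degrees at most $d$ occurs on prescribed sites of the RRG with probability $\asymp N^{-l}$.
\end{itemize}
By (T3), upper bounds may be proved in the pairing model, restricted to simple outcomes.

\section{Fractal dimensions throughout the metal}\label{sec:metal}

\subsection{Estimates near the level spacing}

For an oriented edge $e=(x,y)$, let $\mathsf G_e$ be the $2\times2$ block of $G$ on its endpoints. Given $R$, we call $e$ \emph{regular} if $\|\mathsf G_e\|\le R$ and $\im\mathsf G_e\ge1/R$ as a matrix. The first estimate is proved in Appendices~\ref{app:tree} and~\ref{app:law}.

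\begin{proposition}\label{pr:law}
The metal is open. For each compact subset and each $\theta>0$, there are $R,C,c,\eta_0>0$ with the following property. In the pairing model, for $0<\eta\le\eta_0$, all but a fraction $\theta$ of the edges are regular at $E+i\eta$, with probability at least $1-Ce^{-cN\eta}$.
\end{proposition}

We fix $\theta$ by $(2\theta)^{1/4}=1/(3k^4)$, and a constant $K\ge\max(4R^2,|E|+d+W)$. Let $J=[E-K\eta,E+K\eta]$. The spectral theorem gives
\[
\im G_{yy}(E+i\eta)\le\frac{\sigma_y(J)}{\eta}+\frac2K\im G_{yy}(E+iK\eta).
\]
If the conclusion of Proposition~\ref{pr:law} holds at both $\eta$ and $K\eta$, then $\sigma_y(J)\ge\eta/(2R)$ for at least half of the sites. Summing over them,
\begin{equation}\label{eq:count}
\#\{\text{eigenvalues in }J\}\ge N\eta/(4R).
\end{equation}

Proposition~\ref{pr:law} concerns most sites, whereas high moments depend on the exceptional ones. To treat these, put
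\[
\Lambda=2d+\max W,\qquad r(M)=\Big\lfloor\frac{\log M}{100\,d\log\Lambda}\Big\rfloor,\qquad J_M=\Big[E-\frac{KM}{N},E+\frac{KM}{N}\Big].
\]
Thus $d^{r(M)}\le\Lambda^{r(M)}\le M^{1/(100d)}$.

A site is \emph{tangled} if the subgraph induced on its ball of radius $r(N)$ has more than $k$ independent cycles. Exploring this ball reveals $O(d^{r(N)})$ pairs, and each closes a cycle with probability $O(d^{r(N)}/N)$. A pair of twins spans $d+2$ sites and $2d$ edges if the two are not adjacent, and $d+1$ sites and $2d-1$ edges if they are. Therefore
\begin{equation}\label{eq:rare}
\PP(x\text{ is tangled})\le N^{-d+1/4},\qquad \PP(x\text{ has a twin})\le CN^{-k}.
\end{equation}
In the pairing model, having a twin includes the requirement that the ball of radius two be simple.

We call $x$ a \emph{peak} of $\psi$ if $|\psi(y)|\le d^{\dist(x,y)}|\psi(x)|$ for all $y$ in its component. For any site $y$, a site $x$ that maximizes $d^{-\dist(x,y)}|\psi(x)|$ is a peak, by the triangle inequality. It satisfies $|\psi(y)|\le d^{-\dist(x,y)}|\psi(x)|$. Since $\sum_nd^nd^{-2n}\le2$, summing over $y$ gives
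\begin{equation}\label{eq:peak}
I_q(\psi)\le2\sum_{x\text{ peak}}|\psi(x)|^{2q}\qquad(q\ge1).
\end{equation}
The second estimate is proved in Appendix~\ref{app:site}.

\begin{proposition}\label{pr:site}
Fix a site $x$ and $M_0\le M\le N^{9/10}$, where $M_0$ is a large constant. In the pairing model there are events $\Omega'_M\subset\Omega_M$ that do not depend on the potentials within distance two of $x$. Conditionally on the subgraph induced on the ball of radius two,
\[
\PP(\Omega_M\text{ fails})\le Ce^{-M^c},\qquad \PP(\Omega'_M\text{ fails})\le M^{-4/5}.
\]
On $\Omega_M$, the interval $J_M$ contains an eigenvalue. Suppose further that the graph is simple and $x$ is not tangled. Then $x$ has at most one twin, and every normalized eigenvector with eigenvalue in $J_M$ obeys the following bounds.
\begin{itemize}
\item[(a)] On $\Omega_M$, if $x$ is a peak and has no twin, $|\psi(x)|\le M^{3/5}/\sqrt N$.
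\item[(b)] On $\Omega'_M$, if $x$ has a twin $x'$, $|\phi_x-\phi_{x'}|\,|\psi(x)|\le M^{3/5}/\sqrt N$.
\end{itemize}
\end{proposition}

\subsection{Upper bounds}

Let $\mathcal E$ consist of the eigenvector closest to $E$ and of all eigenvectors with eigenvalue within $1/N$ of $E$. We show that for $q\ge2$
\begin{equation}\label{eq:upper}
\Big\langle\sum_{\psi\in\mathcal E}I_q(\psi)\Big\rangle\le C\big(N^{1-q}+N^{-k-1/2}\big).
\end{equation}
By Eq.~\eqref{eq:peak}, the left side is at most $2N\av{Z}$, where $x$ is a fixed site and
\[
Z=\sum_{\psi\in\mathcal E}|\psi(x)|^{2q}\,\mathbf 1(x\text{ is a peak of }\psi).
\]

Let $M_1$ and $M_2$ be the smallest powers of two in $[M_0,N^{9/10}]$ for which $\Omega_M$ and $\Omega'_M$ hold, respectively. If there is none, set the value equal to $N$. For $M=N$ the conclusions of Proposition~\ref{pr:site} are trivially true. Then $M_1\le M_2$, and all states of $\mathcal E$ lie in $J_{M_1}$. Conditionally on the ball of radius two,
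\begin{equation}\label{eq:tails}
\PP(M_1>t)\le Ce^{-t^c},\qquad\PP(M_2>t)\le Ct^{-7/10}.
\end{equation}
Neither variable depends on the potentials within distance two of $x$, so (T1) can be applied to the interval $J_{M_1}$. There are three cases.

\emph{The site is not tangled and has no twin.} By (a), $Z\le\sigma_x(J_{M_1})(M_1^{6/5}/N)^{q-1}$. Averaging over $\phi_x$ replaces $\sigma_x(J_{M_1})$ by at most $CM_1/N$. All moments of $M_1$ are bounded, so this case contributes at most $CN^{-q}$.

\emph{The site is not tangled and has a twin.} Write $\phi_x=u+t$ and $\phi_{x'}=u-t$. By (b),
\[
Z\le\sigma_x(J_{M_1})\,\min\Big(1,\frac{M_2^{6/5}}{Nt^2}\Big)^{q-1}.
\]
The integral over $u$ gives $CM_1/N$, by (T1) with the projection on the two twins. The integral over $t$ then gives $CM_2^{3/5}N^{-1/2}$. By Eq.~\eqref{eq:tails} and H\"older's inequality, $M_1M_2^{3/5}$ has bounded conditional mean. With Eq.~\eqref{eq:rare}, the contribution is at most $CN^{-k-3/2}$.

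\emph{The site is tangled.} We use $Z\le\sigma_x(J_{M_1})$, average over $\phi_x$, and separate $M_1\le N^{1/4}$ from $M_1>N^{1/4}$. The contribution is at most $CN^{-1}N^{1/4}N^{-d+1/4}=CN^{-k-3/2}$.

This proves Eq.~\eqref{eq:upper}, and hence $\widetilde N_{k+3/2}\le C$. Monotonicity in $q$ gives Theorem~\ref{th:av} for $0<q\le k+3/2$. Equation~\eqref{eq:upper} also gives the upper bound for larger $q$.

For Theorem~\ref{th:typ}, let $\mathcal T$ be the set of graphs with no twins and no tangled sites. Its probability follows from Eq.~\eqref{eq:rare}. Only the first case occurs on $\mathcal T$, which gives the conditional moments for $q\ge2$, and monotonicity gives the rest.

Finally, apply Proposition~\ref{pr:site} at all sites and at a grid of energies of spacing $1/N$, with $M$ a large power of $\log N$. The total failure probability is at most $CN^2e^{-M^c}\le N^{-k}$. A site where $|\psi|$ is largest is a peak, so (a) gives Eq.~\eqref{eq:sup}. \qed

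\subsection{Lower bound from twins}

Let $|E|<W/2$. By (T3), the mean number of non-adjacent twins of $x$ is $\asymp N^{-k}$. There are at most $k$ of them, so one exists with probability at least $cN^{-k}$. Fix such a graph and a twin $x'$. Put $v_\pm=(\delta_x\pm\delta_{x'})/\sqrt2$, and define $u,t$ as above. Then
\[
Hv_-=uv_-+tv_+ .
\]

Let $H_+$ be the compression of $H$ to $v_-^\perp$, with $u$ replaced by $E$. It depends only on the other potentials. Put $G_+=(H_+-E)^{-1}$ and $g=(v_+,G_+v_+)$. We claim that, for a large constant $L$, with probability at least $1/2$,
\begin{equation}\label{eq:L}
|g|\le L,\qquad\|G_+\|\le LN,\qquad\|G_+v_+\|^2\le LN .
\end{equation}

To see this, take a common neighbor $w$ of the twins and write
\[
\sqrt2\,v_+=(H_+-E)\delta_w-v_0,\qquad v_0=(\phi_w-E)\delta_w+\sum_{y\sim w,\ y\ne x,x'}\delta_y .
\]
The spectral measure of $v_+$ is thus dominated by $C$ times the sum of those of $w$ and its neighbors other than $x,x'$. By (T1), its average has a bounded density, as does that of each $\delta_y$ with $y\ne x,x'$.

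It follows that $H_+$ has an eigenvalue within $1/(L'N)$ of $E$ with probability at most $C/L'$. If it has none, then $\|G_+v_+\|^2\le2\|(H_+-E-i/(L'N))^{-1}v_+\|^2$, and the right side has mean at most $CL'N$. Lastly, $2g=E-\phi_w+(v_0,G_+v_0)$ is controlled by (T2). Taking $L'$ and then $L$ large proves the claim.

Now require $|u-E|\le\kappa/N$ and $t^2\le\kappa/N$, for a small constant $\kappa$. This has probability at least $cN^{-3/2}$. The vector $f=v_--tG_+v_+$ satisfies
\[
(H-E)f=(u-E-t^2g)\,v_--t(u-E)g\,v_+ .
\]
Under Eq.~\eqref{eq:L} we get $\|(H-E)f\|\le CL\kappa/N$ and $\|f-v_-\|^2\le L\kappa$.

The compression of $H$ to $v_-^\perp$ has no eigenvalue within $1/(2LN)$ of $E$. By interlacing, $H$ has at most one eigenvalue there. The component of $f$ on the eigenvalues outside this range has norm at most $CL^2\kappa$. For small $\kappa$, the eigenvector closest to $E$ is therefore close to $\pm v_-$, and $|\psi(x)|\ge1/2$. Hence
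\[
\av{I_q}=N\av{|\psi(x)|^{2q}}\ge cN\cdot N^{-k}\cdot N^{-3/2}=cN^{-k-1/2},
\]
which completes the proof of Theorem~\ref{th:av}. \qed

\section{Correlated volumes near the Anderson transition}

We now average over the eigenstates in a window $J=[E-\eta,E+\eta]$. Let $n_J$ be their number, and define
\[
\overline I_q=\frac{\av{\sum_{\lambda\in J}I_q(\psi_\lambda)}}{\av{n_J}},\qquad
\overline N_q=\liminf_{\eta\to0}\,\liminf_{N\to\infty}\big(N^{q-1}\overline I_q\big)^{1/(q-1)}.
\]

\begin{theorem}\label{th:div}
Let $1<q\le k+3/2$. Then $\overline N_q$ is bounded on compact subsets of the metal. It tends to infinity as $(E,W)$ approaches any boundary point $(E_c,W_c)$ of the metal with $W_c>0$ and $|E_c|<2\sqrt k+W_c/2$.
\end{theorem}

\begin{proof}
Boundedness follows from Eq.~\eqref{eq:upper} summed over $O(N\eta)$ energies, from Eq.~\eqref{eq:count}, and from monotonicity in $q$.

For the divergence, H\"older's inequality gives $\sum_{\lambda\in J}|\psi_\lambda(x)|^{2q}\ge\sigma_x(J)^qn_J^{1-q}$. Let $o$ be a site of the infinite tree, and put $Y=\sigma_o(J)/|J|$. Local convergence and Fatou's lemma yield
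\begin{equation}\label{eq:Y}
\liminf_{N\to\infty}N^{q-1}\overline I_q\ge\av{Y^q}/\av{Y}^q .
\end{equation}
The metal is open, so $(E_c,W_c)$ is not metallic. As this point is approached, every subsequential limit $\mu$ of the law of $\Gamma$ is a real solution of Eq.~\eqref{eq:cavity}. Hence $Y\le\im G_{oo}(E+i\eta)$ tends to zero in probability as $(E,W,\eta)\to(E_c,W_c,0)$.

We check that $\av Y$ stays bounded below. Integrating over $\phi_o$ shows that, along such a subsequence,
\[
\liminf\,\av{\im G_{oo}(z)}\ge\frac{\pi}{W_c}\,\PP\Big(\Big|E_c+\sum_{i=0}^k\Gamma_i\Big|<\frac{W_c}2\Big),
\]
with independent $\Gamma_i$ of law $\mu$. The right side is positive if $\mu$ has full support. The support is invariant under $\gamma\mapsto1/(\phi-E_c-k\gamma)$, away from the pole, for each $|\phi|\le W_c/2$. Since $|E_c|<2\sqrt k+W_c/2$, some such map is conjugate to an irrational rotation. As $\mu$ has no atoms, its support contains a point whose orbit avoids the pole, and that orbit is dense in $\mathbb R$.

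The density of states is thus bounded below near $(E_c,W_c)$, and $\av Y\ge c$. The variable $Y/\av Y$ has mean one and tends to zero in probability. Its $q$th moment must therefore diverge, and Eq.~\eqref{eq:Y} finishes the proof.
\end{proof}

\section{Summary and conclusions}

We have shown that eigenstates on the RRG are ergodic wherever the Bethe lattice is metallic. In the notation of Ref.~\cite{PR}, the effective dimensions obey $\widetilde D_q=1-O(1/\log N)$ for $0<q\le k+3/2$, at every metallic disorder. Of the two scenarios left open there, only the ergodic one is possible. The energy-averaged volumes with $1<q\le k+3/2$ are finite inside the metal and diverge at the transition.

Beyond $q=k+3/2$, averaged and typical moments separate. For $k=2$ and $E=0$, every averaged moment with $q\ge7/2$ is of order $N^{-5/2}$. The samples that give this lower bound have probability of order $N^{-5/2}$, so direct sampling at large $N$ will see the ergodic scaling of Theorem~\ref{th:typ}.

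Some questions are not settled here. We have not shown that $\widetilde N_q$ converges as $N\to\infty$, and we have not treated the logarithmic moment that defines $N_0$. Our constants come from a compactness argument, so they do not determine the critical exponent $\nu$.

\appendix

\section{Metallic solution of the cavity equation}\label{app:tree}

The first lemma says that a large value on a tree forces many large values further out. It is a quantitative relative of the zero-forcing rule of Ref.~\cite{AIM}.

\begin{lemma}\label{le:branch}
Let $a,b\ge0$ be functions on generations $0,\dots,n$ of the rooted $k$-ary tree, and let $\Lambda_0\ge1$. Suppose that each node $v$ of generation less than $n$, with children $v_1,\dots,v_k$, satisfies
\begin{equation}\label{eq:ab}
b(v)\le\min_ia(v_i),\qquad a(v)\le\Lambda_0\max\{b(v),b(v_1),\dots,b(v_k)\}.
\end{equation}
Put $h=\max(a,b)$ and $s=2^{\lfloor n/2\rfloor}$. There is a family $\mathcal F_n$, depending only on $n$ and $k$, of at most $k^{4s}$ sets, each made of $s$ nodes of generation $n$, such that $h\ge\Lambda_0^{-n}h({\rm root})$ on some $F\in\mathcal F_n$.
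\end{lemma}

\begin{proof}
Either $b(v)\ge h(v)/\Lambda_0$, or $b(v_i)\ge h(v)/\Lambda_0$ for some $i$. In the first case all children of $v$ have $h\ge h(v)/\Lambda_0$. In the second case this holds for $v_i$ and for all its children. So every node has a child with $h\ge h(v)/\Lambda_0$, and consequently two grandchildren with $h\ge h(v)/\Lambda_0^2$.

Take one single step if $n$ is odd, and then iterate the double step. There are at most $k(k^4)^{s-1}$ possible outcomes.
\end{proof}

Solutions of Eq.~\eqref{eq:cavity} obey $\PP(|\Gamma|>t)\le2/(Wt)$, so they form a tight family. The denominator vanishes with probability zero, so their limits as $z\to E$ solve the equation at $z=E$. The next lemma classifies these limits. The dichotomy is standard, and the use of hyperbolic geometry follows Ref.~\cite{FHS}.

\begin{lemma}\label{le:unique}
For real $z=E$, a solution of Eq.~\eqref{eq:cavity} on the closed upper half-plane is carried either by $\mathbb R$ or by the open half-plane. There is at most one solution of the second kind.
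\end{lemma}

\begin{proof}
Write $y_i=\im\Gamma_i$ and $Y=\sum_{i=1}^ky_i$, so that $\im\Gamma=|\Gamma|^2Y$. The probability $p$ that $\Gamma$ is real satisfies $p=p^k$. Hence it is $0$ or $1$.

Consider a solution of the second kind. Put independent samples on generation $n$ and propagate them to the root with Eq.~\eqref{eq:cavity}. The functions
\[
b=\frac{|\Gamma|^2}{\im\Gamma}=\frac1Y,\qquad a=\frac1{\im\Gamma}=\frac{|\phi-E-\sum_i\Gamma_i|^2}{Y}
\]
satisfy Eq.~\eqref{eq:ab} with $\Lambda_0=d\,[(|E|+W)^2+k]$. Choose $R_0$ with $\PP(h>R_0)\le1/(3k^4)$. Lemma~\ref{le:branch} gives $\PP(h>\Lambda_0^nR_0)\le3^{-s}$, so all moments of $h$ are finite.

Now take two such solutions. Applying the recursion to both, with the same $\phi$, maps the compact convex set of their couplings continuously into itself. By the Schauder--Tychonoff theorem there is an invariant coupling. Let $(\Gamma_i,\Gamma_i')$, $0\le i\le k$, be independent samples of it, and let $(\Gamma,\Gamma')$ be the output of the samples $1,\dots,k$. Put
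\[
\ell_i=\frac{|\Gamma_i-\Gamma_i'|^2}{y_iy_i'},
\]
and define $\ell$ in the same way for the output. These variables are integrable, since $\ell\le4hh'$. The recursion and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
Y\ell=\frac{|\sum_{i=1}^k(\Gamma_i-\Gamma_i')|^2}{Y'}\le\sum_{i=1}^ky_i\ell_i .
\end{equation}

Multiply this by $y_0|g|^2$, where $g=(\phi-E-\sum_{i=0}^k\Gamma_i)^{-1}$. The left side becomes $T\ell$, with
\[
T=y_0Y|g|^2=\frac{\im\Gamma_0\,\im\Gamma}{|1-\Gamma_0\Gamma|^2}\le\frac14 .
\]
The weight $T$ is symmetric in $\Gamma_0$ and $\Gamma$, so $\av{T\ell}=\av{T\ell_0}$. On the right side, exchanging the samples $0$ and $i$ gives $\sum_i\av{y_0y_i|g|^2\ell_i}=\av{T\ell_0}$ as well. Hence Eq.~\eqref{eq:CS} is almost surely an equality.

Equality forces the independent ratios $(\Gamma_i-\Gamma_i')/y_i'$, $1\le i\le k$, to coincide. As $k\ge2$, they equal a deterministic constant $\alpha$, and by invariance so does the ratio for the output. The identity $\Gamma-\Gamma'=\Gamma\Gamma'\sum_i(\Gamma_i-\Gamma_i')$ then reads $\alpha|\Gamma'|^2=\alpha\Gamma\Gamma'$. If $\alpha\neq0$ this says $\Gamma=\overline{\Gamma'}$, which is impossible in the upper half-plane. So $\alpha=0$ and the two solutions agree.
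\end{proof}

\section{Green's function near the level spacing}\label{app:law}

We prove Proposition~\ref{pr:law}. Switchings and the Ward identity have been used to derive approximate cavity equations in Refs.~\cite{BHY,HY} and, at weak disorder, in Ref.~\cite{OA}. Here Lemma~\ref{le:unique} replaces perturbative stability, and a tilt of the measure gives the exponential bound.

By compactness it suffices to work near one metallic point $(E,W)$. On the tree, the block of an edge is
\begin{equation}\label{eq:block}
\begin{pmatrix}1/\Gamma&1\\1&1/\Gamma'\end{pmatrix}^{-1},
\end{equation}
with $\Gamma,\Gamma'$ independent. By the definition of the metal, the non-real solution of Lemma~\ref{le:unique} exists, and it is the limit of a sequence of tree laws. Let $\nu_*$ be the law of Eq.~\eqref{eq:block} for this solution. It is carried by matrices with positive definite imaginary part. Let $\mathcal R$ be the set of laws carried by real matrices.

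For a configuration $X$ of pairing and potentials, let $\nu_X$ be the empirical law of $\mathsf G_e$ over oriented edges. We use the Wasserstein distance $\mathsf W$ for the bounded metric $\|\chi(\mathsf A)-\chi(\mathsf B)\|_2$, where $\chi(\mathsf A)=\mathsf A/(1+\|\mathsf A\|_2)$ and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. It metrizes weak convergence, and $\mathsf W(\nu_*,\mathcal R)>0$.

We need two deterministic bounds, for $\eta\le1$. First, if $X'$ differs from $X$ in a bounded number of pairs and potentials, then
\begin{equation}\label{eq:rank}
\mathsf W(\nu_X,\nu_{X'})\le C/(N\eta).
\end{equation}
Indeed, $G-G'$ has bounded rank and norm at most $2/\eta$, while unit vectors satisfy $\sum_{(x,y)}(|u_x|+|u_y|)(|v_x|+|v_y|)\le4d$. The modified edges contribute $O(1/N)$.

Second, the Ward identity gives $\|\partial_z\mathsf G_e\|_2\le C\|\mathsf G_e\|_2/\eta$. So $\nu_X$ is locally Lipschitz in $z$ with constant $C/\eta$. When the potentials are rescaled, it is Lipschitz in the disorder with constant $C/\eta^2$.

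\subsection{Two alternatives}

Put $\mathcal D=\mathsf W(\nu_X,\mathcal R\cup\{\nu_*\})$. We claim that for each $\epsilon>0$ there is $\kappa>0$ such that, at disorder $W'$,
\begin{equation}\label{eq:alt}
\PP(\mathcal D>\epsilon)\le e^{-\kappa N\eta}\qquad\text{if }|z-E|+|W'-W|\le\kappa\text{ and }N\eta\ge1/\kappa .
\end{equation}

Otherwise there is a sequence with $(z,W')\to(E,W)$, $N\eta\to\infty$ and $-\log\PP(\mathcal D>\epsilon)=o(N\eta)$. Choose $\beta$ with $1-\log\PP(\mathcal D>\epsilon)\ll\beta\ll N\eta$, and define a probability measure by $d\mathbb Q\propto e^{\beta\mathcal D}d\PP$. Then
\begin{equation}\label{eq:tilt}
\mathbb Q(\mathcal D\le\epsilon/2)\le e^{-\beta\epsilon/2}/\PP(\mathcal D>\epsilon)\to0 .
\end{equation}
By Eq.~\eqref{eq:rank}, a bounded modification of $X$ changes the density of $\mathbb Q$ by a factor $1+o(1)$, uniformly. Three facts hold under $\mathbb Q$.
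\begin{itemize}
\item[(i)] Let $S$ be a set of boundedly many sites, chosen without looking at the potentials. By (T2), the block $G_S$ is tight, and this remains true after deleting boundedly many sites. By the Schur complement formula, $G_S^{-1}$ is tight too.
\item[(ii)] If $x\in S$ and $y$ is an independent uniform site, then $G_{xy}\to0$ in probability. This follows from (i) and the Ward identity.
\item[(iii)] With probability tending to one, a uniform site lies on no loop or multiple edge. Indeed, by (T3), any fixed positive fraction of such sites has $\PP$-probability at most $Ce^{-cN}$, whereas $\beta=o(N)$.
\end{itemize}

Choose a uniform site $x$, with neighbors $y_0,\dots,y_k$ in random order. Choose also independent uniform oriented edges $e_i=(u_i,u_i')$, $0\le i\le k$. Replace the edges $xy_i$ and $u_iu_i'$ by $xu_i$ and $y_iu_i'$, and exchange $\phi_x$ with a fresh potential $\phi$. Do nothing unless the set $S$ of sites involved has $3d+1$ elements, which is the case with probability tending to one.

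With the choices recorded, this operation is a $\PP$-preserving involution. It therefore preserves $\mathbb Q$ up to $o(1)$ in total variation. We denote the result by $X'$, $H'$, $G'$.

By (i) and (ii), $G_S^{-1}$ equals, up to $o(1)$ in probability, the direct sum of the inverse blocks of the star $\{x,y_0,\dots,y_k\}$ and of the edges $e_i$. The same is true after the switching, with the star $S'=\{x,u_0,\dots,u_k\}$. Two identities are exact:
\[
(G'_S)^{-1}-G_S^{-1}=(H'-H)_S,\qquad (G_S^{-1})_{xx}=\phi_x-z .
\]
Restricting the first one to $S'$ gives
\[
(G'_{S'})^{-1}=\begin{pmatrix}\phi-z&\mathbf 1^T\\\mathbf 1&\operatorname{diag}(1/\gamma_i)\end{pmatrix}+o(1),\qquad\gamma_i=\frac1{(\mathsf G_{e_i}^{-1})_{11}} .
\]
Here $\gamma_i$ is the Green's function at $u_i$ with $u_i'$ deleted, so it is tight and lies in the upper half-plane. Eliminating $u_1,\dots,u_k$, we find
\begin{equation}\label{eq:switch}
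\big(\mathsf G'_{(x,u_0)}\big)^{-1}=\begin{pmatrix}\phi-z-\sum_{i=1}^k\gamma_i&1\\1&1/\gamma_0\end{pmatrix}+o(1).
\end{equation}

Given $X$, the blocks $\mathsf G_{e_i}$ are independent samples of $\nu_X$. The pair $(\nu_{X'},\mathsf G'_{(x,u_0)})$ has asymptotically the law of $\nu_X$ together with one sample from it. Also, $\mathsf W(\nu_X,\nu_{X'})\to0$.

By (i), the random measures $\nu_X$ have a subsequential limit $\nu$ in law, carried by invertible matrices with finite $\gamma$. Pass to the limit in Eq.~\eqref{eq:switch} and condition on $\nu$. Almost surely, the law of $\gamma$ under $\nu$ solves Eq.~\eqref{eq:cavity}, and $\nu$ is the corresponding law of Eq.~\eqref{eq:block}. Lemma~\ref{le:unique} gives $\nu\in\mathcal R\cup\{\nu_*\}$. This contradicts Eq.~\eqref{eq:tilt} and proves Eq.~\eqref{eq:alt}.

\subsection{Selecting the metallic alternative}

Take $\epsilon<\mathsf W(\nu_*,\mathcal R)/3$. The neighborhood in Eq.~\eqref{eq:alt} contains a fixed point $(z_0,W_0)$, with $\im z_0>0$, whose tree law is within $\epsilon/2$ of $\nu_*$. By (T3) and Eq.~\eqref{eq:rank}, we have $\mathsf W(\nu_X,\nu_*)\le\epsilon$ at that point with probability at least $1-Ce^{-cN}$.

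Let $|z-E|\le\kappa/3$, $|W'-W|\le\kappa/3$ and $N\eta\ge1/\kappa$. Go from $(z_0,W_0)$ to $(\operatorname{Re}z+i\kappa/3,W')$ in a bounded number of steps, and then decrease the imaginary part geometrically to $\eta$. By the Lipschitz bounds, the steps can be chosen so that each moves $\nu_X$ by at most $\epsilon$. If $\mathcal D\le\epsilon$ at every step, $\nu_X$ cannot leave the $\epsilon$-neighborhood of $\nu_*$. Summing Eq.~\eqref{eq:alt} over the steps gives
\[
\PP\big(\mathsf W(\nu_X,\nu_*)>\epsilon\big)\le Ce^{-cN\eta}.
\]
For $N\eta<1/\kappa$ this holds after enlarging $C$.

Letting $N\to\infty$ at fixed $z$ shows that the tree law tends to $\nu_*$ as $(z,W')\to(E,W)$. It also shows that all nearby points are metallic. Finally, for large $R$, the open condition $\|\mathsf G\|<R$, $\im\mathsf G>1/R$ has $\nu_*$-probability greater than $1-\theta$. The same then holds for all laws close enough to $\nu_*$. \qed

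\section{Amplitude at a prescribed site}\label{app:site}

We prove Proposition~\ref{pr:site}. Put $r=r(M)$, $\eta=M/N$, $z=E+i\eta$ and $\zeta=M^{-1/20}$. The idea of exploiting the random attachment of the boundary of a ball is due to Ref.~\cite{BHY}.

\subsection{Removing a ball}

Reveal the ball $B$ of radius $r$ around $x$ and all pairs inside it. If an odd number of half-edges leaves $B$, follow the first of them, add the site reached, and reveal all pairs inside the enlarged set. The resulting set $B^+$ has an even number $2m\le Cd^r$ of outgoing half-edges. At most $d$ of those leaving $B$ have been absorbed. We condition on all these data.

Group the outgoing half-edges into $m$ couples, in a fixed way. Delete $B^+$, and join the two outer partners of the $j$th couple into a new edge $e_j$. This is a bijection between the admissible pairings and the pairings of the outside with $m$ distinct marked oriented edges. So the outside, with Hamiltonian $\hat H$ and resolvent $\hat G$, is an unconditioned pairing model. Given it, $e_1,\dots,e_m$ are a uniform sample of its edges without replacement.

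Except with probability $Ce^{-cM}$, the conclusion of Proposition~\ref{pr:law} holds for $\hat H$ at $\eta$ and at $K\eta$. Fix such an $\hat H$. By Eq.~\eqref{eq:count}, it has at least $cM$ eigenvalues in $J_M$. The matrix $H$ differs from $\hat H\oplus H_{B^+}$ by rank $O(m)\ll M$, so it also has an eigenvalue in $J_M$.

\subsection{Good boundary edges}

Call an index $j$ regular if $e_j$ is regular for $\hat G(z)$. Let $\Pi$ be the orthogonal projection on the span of the vectors $\hat G\delta_u$, where $u$ runs over the endpoints of the irregular $e_i$. A regular index $j$ is \emph{good} if both endpoints $y$ of $e_j$ satisfy
\begin{equation}\label{eq:good}
\|\Pi\delta_y\|^2\le\zeta^2\eta,\qquad|\hat G_{yu}|\le\zeta\ \text{ for all endpoints $u$ of the other regular $e_i$}.
\end{equation}
All other indices are \emph{bad}.

Condition on the irregular indices and their edges. The other marked edges are then a uniform sample of the regular edges. Since $\Pi$ has rank at most $2m$, at most $2m/(\zeta^2\eta)$ sites violate the first condition. By the Ward identity, for a given $u$ at most $R/(\zeta^2\eta)$ sites violate the second. So, in any order of drawing, a new edge violates the first condition, or the second relative to an earlier edge, with conditional probability at most
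\[
p=CmM^{-9/10}.
\]
In particular, all regular indices are good except with probability $mp\le M^{-4/5}/2$.

Let $F'$ be a nonempty set of regular indices. Draw the other regular indices first, and then $F'$ in increasing or in decreasing order. If all of $F'$ is bad, then in one of the two orders at least half of $F'$ commits a violation when drawn. This has probability at most $2^{|F'|+1}p^{|F'|/2}\le(4\sqrt p)^{|F'|}$. Any $l$ given indices are all irregular with probability at most $\theta^l$. Summing over the regular part $F'$ of an arbitrary index set $F$, we obtain
\begin{equation}\label{eq:allbad}
\PP(\text{all of $F$ is bad})\le(\theta+4\sqrt p)^{|F|}\le(2\theta)^{|F|}.
\end{equation}

Now let $H\psi=\lambda\psi$ with $\lambda\in J_M$, and let $f$ be the restriction of $\psi$ to the outside. Suppose $e_j=(y,y')$ replaces the edges from $y$ to $v\in B^+$ and from $y'$ to $v'\in B^+$. Put
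\[
\omega_j=[\psi(y')-\psi(v)]\,\delta_y+[\psi(y)-\psi(v')]\,\delta_{y'} .
\]
Then $(\hat H-\lambda)f=\sum_i\omega_i$, or equivalently
\begin{equation}\label{eq:f}
f=\sum_i\hat G\omega_i+(\lambda-z)\hat Gf .
\end{equation}
In particular, $\|\sum_i\hat G\omega_i\|\le K+2$. Define
\[
U=\max_{i\ \rm regular}\|\omega_i\|_1,\qquad\xi=\sqrt\eta+m\zeta U .
\]

Evaluate Eq.~\eqref{eq:f} at an endpoint $y$ of a good edge $e_j$.
\begin{itemize}
\item The last term is at most $(K+1)\sqrt{R\eta}$, by the Ward identity.
\item The regular indices $i\ne j$ contribute at most $m\zeta U$.
\item The irregular indices sum to a vector in the range of $\Pi$, of norm at most $K+2+mU\sqrt{R/\eta}$. By Eq.~\eqref{eq:good}, its value at $y$ is at most $C\xi$.
\end{itemize}
Hence $\|f|_{e_j}-\hat{\mathsf G}_{e_j}\omega_j\|\le C\xi$. Both $f$ and $\omega_j$ are real, and $\im\hat{\mathsf G}_{e_j}\ge1/R$. Taking the imaginary part bounds $\omega_j$, and the real part then bounds $f|_{e_j}$. For every good $j$ we get
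\begin{equation}\label{eq:small}
\|\omega_j\|_1+|\psi(y)|+|\psi(y')|+|\psi(v)|+|\psi(v')|\le C\xi .
\end{equation}

\subsection{From the boundary to the center}

Call an oriented edge $(y,w)$ of the subgraph induced on $B$ \emph{free} if it is a bridge and the side of $w$ is a tree that does not contain $x$. We consider only free edges with $\dist(x,y)\le2$.

The oriented edges that continue a free edge form a $k$-ary tree. Its generation $n=r-\dist(x,y)$ consists of edges leaving $B$. On this tree, let $a$ be $|\psi|$ at the tail of an edge and $b$ be $|\psi|$ at its head. The eigenvalue equation gives Eq.~\eqref{eq:ab} with $\Lambda_0=\Lambda$.

Each set in $\mathcal F_n$ involves at least $(s-d)/2\ge s/4$ indices $j$. By Eq.~\eqref{eq:allbad} and the choice of $\theta$, the probability that some set involves no good index is at most
\[
k^{4s}(2\theta)^{s/4}=3^{-s},\qquad s\ge2^{(r-3)/2}\ge M^c .
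\]

We define $\Omega_M$ by two requirements: $\hat H$ is as fixed above, and every such set, for each of the boundedly many free edges, involves a good index. We define $\Omega'_M$ by requiring in addition that all regular indices be good. These events have the stated probabilities, and they do not depend on the potentials in $B$. On $\Omega_M$, Lemma~\ref{le:branch} and Eq.~\eqref{eq:small} give
\begin{equation}\label{eq:free}
|\psi(y)|\le C\Lambda^r\xi\qquad\text{whenever $y$ is the tail of a free edge and }\dist(x,y)\le2 .
\end{equation}

Assume now that the graph is simple and $x$ is not tangled. Remove leaves from the subgraph induced on $B$ until none is left, and call the remainder the core. Let $S$ be the set of sites of degree $d$ in the core. A nonempty core is connected, has minimum degree at least two, and has at most $k$ independent cycles. Therefore
\[
(d-2)|S|\le\sum_{v\in\rm core}(\deg v-2)\le2(k-1)=2(d-2),
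\]
so $|S|\le2$. If $x\notin S$, then $x$ is the tail of a free edge. If $x\in S$, then every site outside $S$ within distance two of $x$ is such a tail. A site and its twin both belong to $S$, so $x$ has at most one twin.

\emph{Proof of (a).} We first show that $|\psi(x)|\le C\Lambda^r\xi$. If $x\notin S$, this is Eq.~\eqref{eq:free}. If $x\in S$, it has a neighbor $w\notin S$ whose only neighbor in $S$ is $x$, since otherwise the second element of $S$ would be its twin. Equation~\eqref{eq:free} then bounds every term of the eigenvalue equation at $w$ except $\psi(x)$, and the bound follows.

As $x$ is a peak, $U\le4d^{r+2}|\psi(x)|$. Thus
\[
|\psi(x)|\le C\Lambda^r\sqrt{M/N}+C\Lambda^{3r}M^{-1/20}|\psi(x)| .
\]
Since $\Lambda^{3r}\le M^{1/100}$, the last term can be absorbed for $M\ge M_0$. This gives (a).

\emph{Proof of (b).} On $\Omega'_M$, Eq.~\eqref{eq:small} holds for all regular indices. Hence $U\le C(\sqrt\eta+m\zeta U)$, and so $\xi\le C\sqrt\eta$. Now $S=\{x,x'\}$. The eigenvalue equation at a common neighbor gives $|\psi(x)+\psi(x')|\le C\Lambda^r\sqrt\eta$. The sum of the equations at $x$ and $x'$ is
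\[
(\phi_x-\phi_{x'})\psi(x)+(\phi_{x'}-\lambda+A_{xx'})\,[\psi(x)+\psi(x')]=-2\sum_w\psi(w),
\]
where $w$ runs over the common neighbors. It follows that $|\phi_x-\phi_{x'}|\,|\psi(x)|\le C\Lambda^r\sqrt{M/N}\le M^{3/5}/\sqrt N$. \qed

\begin{thebibliography}{99}
\bibitem{DeLuca} A. De Luca, B. L. Altshuler, V. E. Kravtsov, and A. Scardicchio, Phys. Rev. Lett. \textbf{113}, 046806 (2014).
\bibitem{KAI} V. E. Kravtsov, B. L. Altshuler, and L. B. Ioffe, Ann. Phys. \textbf{389}, 148 (2018).
\bibitem{MF} A. D. Mirlin and Y. V. Fyodorov, Phys. Rev. Lett. \textbf{72}, 526 (1994); Y. V. Fyodorov and A. D. Mirlin, Phys. Rev. Lett. \textbf{67}, 2049 (1991).
\bibitem{TM} K. S. Tikhonov and A. D. Mirlin, Statistics of eigenstates near the localization transition on random regular graphs, arXiv:1810.11444.
\bibitem{TMc} K. S. Tikhonov and A. D. Mirlin, Phys. Rev. B \textbf{99}, 214202 (2019).
\bibitem{PR} M. Pino and J. E. Roman, Correlated volumes for extended wavefunctions on a random-regular graph, arXiv:2311.07690.
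\bibitem{BHY} R. Bauerschmidt, J. Huang, and H.-T. Yau, Local Kesten--McKay law for random regular graphs, Commun. Math. Phys. \textbf{369}, 523 (2019).
\bibitem{HY} J. Huang and H.-T. Yau, Spectrum of random $d$-regular graphs up to the edge, Commun. Pure Appl. Math. \textbf{77}, 1635 (2024).
\bibitem{AS} N. Anantharaman and M. Sabri, Quantum ergodicity for the Anderson model on regular graphs, J. Math. Phys. \textbf{58}, 091901 (2017).
\bibitem{OA} OpenAI, Fixed-energy universality for weak Anderson disorder on random regular graphs, preprint (October 2026), github.com/openai/math.
\bibitem{LL} S. Liu and P. Lopatto, Mobility edge for the Anderson model on random regular graphs, arXiv:2603.14230.
\bibitem{TEN} D. Kochergin, I. M. Khaymovich, O. Valba, and A. Gorsky, Anatomy of the fragmented Hilbert space: eigenvalue tunneling, quantum scars and localization in the perturbed random regular graph, arXiv:2305.14416.
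\bibitem{GSS} S. Gnutzmann, H. Schanz, and U. Smilansky, Phys. Rev. Lett. \textbf{110}, 094101 (2013).
\bibitem{CSTV} L. F. Cugliandolo, G. Schehr, M. Tarzia, and D. Venturelli, Multifractal phase in the weighted adjacency matrices of random Erd\H{o}s--R\'enyi graphs, arXiv:2404.06931.
\bibitem{VKLA} C. Vanoni, V. E. Kravtsov, A. V. Lunkin, and B. L. Altshuler, Semi-fractality and localization on a chiral Cayley tree, arXiv:2607.18179.
\bibitem{AAT} R. Abou-Chacra, D. J. Thouless, and P. W. Anderson, J. Phys. C \textbf{6}, 1734 (1973).
\bibitem{Klein} A. Klein, Extended states in the Anderson model on the Bethe lattice, Adv. Math. \textbf{133}, 163 (1998).
\bibitem{AW} M. Aizenman and S. Warzel, \emph{Random Operators: Disorder Effects on Quantum Spectra and Dynamics} (American Mathematical Society, 2015).
\bibitem{Wormald} N. C. Wormald, Models of random regular graphs, in \emph{Surveys in Combinatorics, 1999} (Cambridge University Press, 1999), p. 239.
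\bibitem{AIM} AIM Minimum Rank--Special Graphs Work Group, Zero forcing sets and the minimum rank of graphs, Linear Algebra Appl. \textbf{428}, 1628 (2008).
\bibitem{FHS} R. Froese, D. Hasler, and W. Spitzer, Commun. Math. Phys. \textbf{269}, 239 (2007).
\end{thebibliography}

\end{document}
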